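\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}

\title[Wetting in two dimensions]{The wetting transition of the two-dimensional free field is of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a two-dimensional Gaussian interface which lies above a hard wall and receives a reward $b$ for each contact with it. This is the basic model of short-range wetting in three-dimensional space. The interface is known to unbind at a critical reward $b_c$, but the order of the transition has remained open. We prove that the order is infinite: the free energy satisfies $F(b_c+\delta)=o(\delta^p)$ for every $p$. The result holds for a square well of any width and for $\delta$-pinning. It follows from the sharper statement that the contact fraction equals $F^{1+o(1)}$ near $b_c$. As a corollary, the thickness of the wetting film diverges faster than any multiple of $\log(1/\delta)$.
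\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{The model}
Let $\Lambda_N=\{1,\dots,N-1\}^2$. An interface is a function $\phi:\Z^2\to\R$ which vanishes outside $\Lambda_N$. Its energy is
\[
\cE(\phi)=\frac12\sum_{\{x,y\}:\,x\sim y}(\phi_x-\phi_y)^2 .
\]
Fix a width $a\ge0$. The wall and the reward $b$ are described by the measure
\[
\pi_b(dy)=\one_{\{y>a\}}\,dy+e^b\times
\begin{cases}\one_{\{0\le y\le a\}}\,dy&\text{if $a>0$ (square well)},\\
\delta_0(dy)&\text{if $a=0$ ($\delta$-pinning)}.\end{cases}
\]
The wetting measure is
\[
P_{N,b}(d\phi)=\frac1{Z_N(b)}\,e^{-\cE(\phi)}\prod_{x\in\Lambda_N}\pi_b(d\phi_x),
\]
and $\cC=\{x:\phi_x\le a\}$ is the set of \emph{contacts}. The reward draws the interface towards the wall. The wall pushes it away, because the interface needs room for its downward fluctuations.

\subsection{Previous results and physical motivations}
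Our starting point is the paper of P\'etr\'elis \cite{Pet} on a directed polymer that is attracted by a line and repelled by the half-plane below it. With infinite repulsion, this is the wetting model for a one-dimensional interface. Its homogeneous version is solvable: the critical reward is $\log2$, and the free energy grows quadratically above it. That exponent is the reason why disorder is marginal in \cite{Pet}. The question discussed there, whether weak disorder separates the quenched and annealed critical points, was answered in \cite{GLT,BL}.

A liquid film on a solid substrate is bounded by a surface, so the case of direct physical interest is the two-dimensional one defined above. It has no renewal structure, and the critical behavior is a problem even without disorder. The renormalization analyses of Br\'ezin, Halperin and Leibler \cite{BHL}, Lipowsky, Kroll and Zia \cite{LKZ} and Fisher and Huse \cite{FH} predict exponents that depend on the range of the attraction. For a sufficiently short range they predict an essential singularity in place of a power law.

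On the mathematical side, Caputo and Velenik \cite{CV} proved that a wetting transition exists in dimension two. In dimension three and higher every positive reward localizes the field \cite{BDZ}, and the behavior at small reward is known \cite{GL}. Without the wall, the two-dimensional field is pinned by every positive reward \cite{BV}, and disorder turns that transition into one of infinite order \cite{Lac2}. Wetting is also well understood for the integer-valued solid-on-solid model at low temperature, where the interface is rigid; see \cite{Lac1} and, with disorder, \cite{Choi}. We refer to \cite{Vel} for a survey. For the model considered here, we know of no published upper bound on the free energy near $b_c$ other than the linear one given by convexity.

\subsection{The free energy}
Let $Z_N^{\rm free}=\int e^{-\cE(\phi)}\prod_{x\in\Lambda_N}d\phi_x$ and
\[
F(b)=\lim_{N\to\infty}\frac1{N^2}\log\frac{Z_N(b)}{Z_N^{\rm free}} .
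\]
It is standard that this limit exists and is convex, nondecreasing and nonnegative (see \cite{CV,GL,Vel}). We write $F'$ for the right derivative. Wherever $F$ is differentiable, $F'$ is the limiting fraction of sites that are contacts. The interface is \emph{localized} if $F(b)>0$, and we set $b_c=\sup\{b:F(b)=0\}$.

\begin{proposition}\label{pro:bc}
The critical point $b_c$ is finite. If $a>0$, then $b_c>0$.
\end{proposition}

The existence of the transition is due to \cite{CV}. We include a short proof for $a>0$, since we need the statement for wells of every width.

\subsection{The critical behavior}
Our main result is the following.

\begin{theorem}\label{theo}
For every $a\ge0$,
\begin{equation}\label{eq:main}
\lim_{b\downarrow b_c}\frac{\log F'(b)}{\log F(b)}=1 .
\end{equation}
In particular, for every $p>0$,
\[
\lim_{\delta\downarrow0}\delta^{-p}F(b_c+\delta)=0
\qquad\text{and}\qquad
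\lim_{\delta\downarrow0}\delta^{-p}F'(b_c+\delta)=0 .
\]
\end{theorem}

\begin{rem}
The theorem excludes a first-order transition and every finite critical exponent. The physical prediction is more precise, namely $\log(1/F(b_c+\delta))=\delta^{-1+o(1)}$. We do not prove this rate.
\end{rem}

\begin{rem}
Suppose that $b$ is replaced by independent rewards $b+s\zeta_x$, as in \cite{Pet}. By Jensen's inequality, the quenched free energy is at most $F(b+\log\mathbb Ee^{s\zeta_0})$. It therefore also vanishes faster than any power at the annealed critical point. We do not study the quenched critical point here.
\end{rem}

\begin{corollary}\label{cor}
Let $T(b)=\liminf_N N^{-2}\sum_{x\in\Lambda_N}P_{N,b}(\phi_x)$ be the mean thickness of the film. As $\delta\downarrow0$,
\[
T(b_c+\delta)\ge\Big(\frac1{\sqrt{2\pi}}-o(1)\Big)\log\frac1{F(b_c+\delta)},
\qquad\text{hence}\qquad \frac{T(b_c+\delta)}{\log(1/\delta)}\to\infty .
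\]
\end{corollary}

Here and below $P(X)$ denotes the expectation of $X$ under $P$.

\subsection{The confined model}
The proof goes through a model with a small mass $m>0$. Put
\[
k=\log\frac1m,\qquad g=\frac1{2\pi},\qquad c_*=2\sqrt g=\sqrt{2/\pi}<1 .
\]
On the torus $\T=(\Z/N\Z)^2$, for $H\ge0$ and $J:\T\to\R$, define the probability measure
\[
\nu_{H,J}(d\phi)\propto\exp\Big(-\cE(\phi)-\frac{m^2}2\sum_x(\phi_x-H)^2+\sum_xJ_x\phi_x\Big)\prod_x\pi_b(d\phi_x).
\]
We write $\nu_H=\nu_{H,0}$, $h_H=\nu_H(\phi_0)$ and $\rho_H=\nu_H(0\in\cC)$.

Without any reward, the wall repels this field to a height close to $c_*k$. The next statement says that the reward cannot lower it, unless the reward produces a free energy larger than $m^2$.

\begin{proposition}\label{pro:height}
Let $\eps>0$, and let $I$ be a compact interval, contained in $(0,\infty)$ if $a>0$. There is $m_0>0$ such that, if $m\le m_0$, $b\in I$ and $F(b)\le m^2$, then for all large $N$
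\[
h_0\ge(1-\eps)\,c_*k .
\]
\end{proposition}

The mechanism is a balance of forces. The mean force that the substrate exerts on a site is the probability of a contact, multiplied by the mean force per contact. The second factor becomes more attractive when the interface is lifted. If $h_0$ were too small, we could lift the interface to a height slightly below $c_*k$. It would then make isolated contacts with a density much larger than $m^2$. We show that these contacts produce a net attraction of nearly the same order, which the mass term is too weak to balance.

\section{Proof of the theorem and propositions}

\subsection{Preliminaries}
Constants $c,C>0$ depend only on $a$ and $I$, and constants with an index $\tau$ may also depend on a parameter $\tau$. We always take $m$ small, and then $N$ large. We write $B_R(w)$ for the set of sites at Euclidean distance at most $R$ from $w$, and $B_R=B_R(0)$. The Laplacian is $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$. The potential kernel $\fa$ satisfies $\fa(0)=0$, $\Delta\fa=\delta_0$ and $\fa(x)=g\log|x|+O(1)$. Moreover
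\[
G:=(m^2-\Delta)^{-1}(0,0)=gk+O(1).
\]
These facts and the other random walk estimates below can be found in \cite{LL}.

We use the Holley--Preston inequality \cite{Pre} in the following form, and refer to it as \emph{monotonicity}. A probability measure proportional to $e^{-\cE(\phi)}\prod_xw_x(d\phi_x)$ increases stochastically if the boundary values are raised, or if some $w_x$ increases in the likelihood ratio order. Examples of the latter are multiplying $w_x$ by an increasing function, and replacing a weight carried by $[0,a]$ by one carried by $(a,\infty)$.

Finally, set
\[
\lambda=4+m^2,\qquad S_x=\sum_{y\sim x}\phi_y+m^2H+J_x .
\]
Given the other heights, $\phi_x$ has a law proportional to $q(y)\pi_b(dy)$, where $q(y)=e^{S_xy-\lambda y^2/2}$.

\begin{lemma}[Balance of forces]\label{lem:force}
There is an increasing function $\Gamma:\R\to\R$, with $\Gamma'\ge c$ on $[0,\infty)$, for which the following holds. Under $\nu=\nu_{H,J}$, let
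\[
u(x)=\nu(\phi_x),\qquad\rho(x)=\nu(x\in\cC),\qquad\gamma(x)=\nu(\Gamma(S_x)\mid x\in\cC).
\]
Then
\begin{equation}\label{eq:force}
(m^2-\Delta)u=m^2H+J-\rho\gamma .
\end{equation}
The function $\rho$ is nonincreasing in $(H,J)$, and $\gamma$ is nondecreasing in $(H,J)$.
\end{lemma}

\begin{proof}
Since $(S_x-\lambda y)q(y)=q'(y)$, we have
\[
\nu(S_x-\lambda\phi_x)=\nu\big(\Gamma(S_x)\one_{\{x\in\cC\}}\big),\qquad
\Gamma(S_x):=\frac{\int q'\,d\pi_b}{\int_{[0,a]}q\,d\pi_b}.
\]
This is \eqref{eq:force}. If $a=0$, then $\Gamma(S)=S-e^{-b}$. If $a>0$, let $\hat q=q/\int_0^aq$ and $\bar y=\int_0^ay\hat q(y)\,dy$. Then
\begin{equation}\label{eq:Gamma}
\Gamma(S)=(1-e^{-b})\hat q(a)-\hat q(0),\qquad
\Gamma'(S)=(1-e^{-b})\hat q(a)(a-\bar y)+\hat q(0)\bar y .
\end{equation}
The derivative is continuous and positive, and it tends to $1-e^{-b}$ as $S\to\infty$. The last assertion follows from monotonicity, applied to $\nu$ and to $\nu(\,\cdot\mid x\in\cC)$.
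\end{proof}

When $J=0$ the function $\gamma$ is a constant $\gamma_H$, and \eqref{eq:force} becomes
\begin{equation}\label{eq:balance}
\rho_H\gamma_H=m^2(H-h_H).
\end{equation}
In particular $\gamma_0<0$. Although $\nu_H$ is not log-concave, the lemma gives it Gaussian tails.

\begin{lemma}\label{lem:tails}
For $t\ge0$,
\[
\nu_H(e^{t\phi_0})\le e^{t\max(H,h_H)+t^2G/2},\qquad
\nu_0(e^{-t\phi_0})\le e^{-th_0+t^2G/2}.
\]
\end{lemma}

\begin{proof}
Take $J=t\delta_0$. Then $\gamma\ge\gamma_H$ and $\rho\le\rho_H$, so $\rho\gamma\ge\min(\rho_H\gamma_H,0)$. By \eqref{eq:force} and \eqref{eq:balance},
\[
(m^2-\Delta)u\le m^2\max(H,h_H)+t\delta_0 .
\]
Hence $u(0)\le\max(H,h_H)+tG$. Since $u(0)=\frac d{dt}\log\nu_H(e^{t\phi_0})$, the first bound follows.

Now take $H=0$ and $J=-t\delta_0$. Then $\gamma\le\gamma_0<0$ and $\rho\ge\rho_0$, so $\rho\gamma\le-m^2h_0$. Hence $u(0)\ge h_0-tG$, which gives the second bound.
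\end{proof}

We next condition on the contact set. For $A\subset\T$ let $\nu^A=\nu_{H,J}(\,\cdot\mid\cC=A)$ and $u_A(x)=\nu^A(\phi_x)$. This measure does not depend on $b$, and it decreases when $A$ grows. It is a Gaussian measure restricted to a convex set. The Brascamp--Lieb inequality \cite{BrL}, applied to its exponential tilts, gives for every $\xi:\T\to\R$ and $t\ge0$
\begin{equation}\label{eq:BL}
\nu^A\big(\langle\xi,\phi-u_A\rangle\ge t\big)\le e^{-t^2/2\sigma^2},\qquad
\sigma^2=\langle\xi,(m^2-\Delta)^{-1}\xi\rangle .
\end{equation}
We call $\sigma^2$ the \emph{Gaussian variance} of $\langle\xi,\phi\rangle$. If $\xi$ is supported in $B_{1/m}$, with $\sum\xi_x=0$ and $\sum|\xi_x|\le2$, then
\begin{equation}\label{eq:var}
\sigma^2\le1-\sum_{x,y}\xi_x\xi_y\,\fa(x-y).
\end{equation}

For $w\notin A$, let $p_A(w)$ be the density of $\phi_w$ at the point $a$ under $\nu^A$. Suppose that $J\ge-1$. Integration by parts gives the first relation in
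\begin{equation}\label{eq:wall}
(m^2-\Delta)u_A(w)=m^2H+J_w+p_A(w),\qquad
0\le p_A(w)\le C\,\nu^A(\phi_w\le a+1).
\end{equation}
The second holds because $S_w\ge-1$, so that $q\ge c\,q(a)$ on $[a,a+1]$.

\begin{lemma}\label{lem:cond}
Let $0\le H\le k$ and $J=0$.
\begin{enumerate}
\item[(i)] $u_A\le2k$ for every $A$.
\item[(ii)] If $0\in A$, then $\nu^A(S_0)\le C$, where $C$ depends only on $a$.
\item[(iii)] Fix $\tau>0$. If $m$ is small, $e^{k/2}\le R\le e^k/k^3$ and $A\cap B_R(w)=\emptyset$, then $u_A(w)\ge c_*\log R-\tau k$.
\end{enumerate}
By monotonicity, {\rm(i)} and {\rm(ii)} also hold for $J\le0$.
\end{lemma}

\begin{proof}
(i) Suppose that the maximum of $u_A$ exceeds $2k$ and is attained at $w$. Then $w\notin A$, and \eqref{eq:wall} gives $p_A(w)\ge m^2k$. But \eqref{eq:BL} and \eqref{eq:wall} give $p_A(w)\le Ce^{-(2k-a-1)^2/2G}\le m^{10}$.

(ii) By monotonicity we may take $A=\{0\}$. Let $D=B_{e^{k/2}}\setminus\{0\}$. For $w\in D$, the Gaussian variance of $\phi_w-\phi_0$ is at most $C\log(2+|w|)$. So there is a constant $C_1$ such that $u_A(w)\ge C_1\fa(w)$ implies $p_A(w)\le|w|^{-3}$. We increase $C_1$ so that $C_1\fa\ge2k$ on the outer boundary of $D$. With $G_D$ the Green function of $-\Delta$ in $D$, put
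\[
\bar u(w)=a+C_1\fa(w)+\sum_{y\in D}G_D(w,y)\big(|y|^{-3}+m^2k\big).
\]
By \eqref{eq:wall}, $u_A-\bar u$ is subharmonic at the points of $D$ where it is positive. It is nonpositive on the boundary of $D$, so $u_A\le\bar u$. For $w\sim0$ we have $G_D(w,y)\le G_D(w,w)\le1$, and therefore $\bar u(w)\le C$.

(iii) Let $P$ be the massless Gaussian field with zero boundary values in the square of side $R$ centered at $w$. Let $\Omega$ be the event that it is nonnegative on $B_{R/4}(w)$. Bolthausen, Deuschel and Giacomin \cite{BDG} proved that, as $R\to\infty$,
\begin{equation}\label{eq:BDG}
P(\Omega)\ge e^{-C\log^2R},\qquad
\frac{\phi_w}{\log R}\to c_*\quad\text{in probability under }P(\,\cdot\mid\Omega).
\end{equation}
By monotonicity, $\nu^A$ dominates in this square the measure $P(\,\cdot\mid\Omega)$ reweighted by $W=\exp(-\frac{m^2}2\sum\phi_x^2)\le1$. We have $P(\max|\phi|>k^2)\le e^{-ck^3}$ and $m^2R^2k^4\to0$. Thus $W\to1$ in probability under $P(\,\cdot\mid\Omega)$. The claim follows from \eqref{eq:BDG} and $\phi_w\ge0$.
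\end{proof}

Let $Z^\T_N(b,H)$ be the normalizing constant of $\nu_H$. In Appendix A.1 we check that boundary conditions do not matter, in the following sense. For fixed $m$, $0\le H\le k$ and $b_1<b_2$,
\begin{gather}
\limsup_{N}\frac1{N^2}\log\frac{Z^\T_N(b,H)}{Z^{\rm free}_N}\le F(b),\label{eq:bc1}\\
F(b_2)-F(b_1)\le(b_2-b_1)\limsup_N\rho_0\big|_{b=b_2}.\label{eq:bc2}
\end{gather}

\subsection{Proof of Proposition \ref{pro:bc}}
Restricting all heights to $[0,a]$ gives $F(b)\ge b-C$, so $b_c<\infty$. For $a=0$, the bound $b_c>-\infty$ is proved in \cite{CV}.

Let $a>0$, so that $F(0)=0$. For $S\ge0$, \eqref{eq:Gamma} gives $\Gamma(S)\le Cb(1+S)-e^{-aS}/a$, with $C$ depending only on $a$. By Lemma \ref{lem:cond}(ii) and Jensen's inequality, there are $b>0$ and $c>0$ such that $\gamma_0\le-c$ for all small $m$. Then \eqref{eq:balance} and Lemma \ref{lem:cond}(i) give $\rho_0\le Cm^2k$. We apply \eqref{eq:bc2} with $b_1=0$, $b_2=b$ and let $m\to0$. This gives $F(b)=0$. \qed

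\subsection{Proof of Proposition \ref{pro:height}}
Fix $\eta\in(0,1/10]$. We assume that
\begin{equation}\label{eq:contra}
F(b)\le m^2\qquad\text{and}\qquad h_0\le(1-4\eta)c_*k,
\end{equation}
and derive a contradiction for small $m$. Let $\tau\le\eta^2$ be a small positive constant, to be fixed in Steps 4 and 6. Set
\[
\ell=(1-\eta)k,\qquad h^*=c_*\ell,\qquad r=e^{\ell-\tau k},\qquad r_1=e^{\ell-2\tau k}.
\]
We use the events
\[
E_R=\{\cC\cap B_R=\emptyset\}\quad\text{(a hole)},\qquad
I_R=\{\cC\cap B_R=\{0\}\}\quad\text{(an isolated contact)}.
\]

\subsubsection{STEP 1: lifting the interface}
The function $H\mapsto h_H$ is continuous and increasing, and it tends to infinity. Choose $H^*>0$ with $h_{H^*}=h^*$. We claim that
\begin{equation}\label{eq:Hstar}
H^*\le h^*+k^{2/3}\le k .
\end{equation}
Suppose that the first inequality fails. For $H\in[h^*,H^*]$ we have $H-h_H\ge H-h^*$. Also $\gamma_{H^*}>0$ by \eqref{eq:balance}. So for $H\ge H^*$ we have $\gamma_H>0$, that is, $H-h_H>0$. Since $\partial_H\log Z_N^\T=-N^2m^2(H-h_H)$, we obtain
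\[
\frac1{N^2}\log\frac{Z_N^\T(b,h^*)}{Z_N^\T(b,\infty)}\ge\frac12m^2k^{4/3}.
\]
Here $Z_N^\T(b,\infty)$ is the partition function of the massive Gaussian field with no wall. Therefore
\[
\lim_N\frac1{N^2}\log\frac{Z_N^\T(b,\infty)}{Z_N^{\rm free}}
=-\frac12\int_{[-\pi,\pi]^2}\log\Big(1+\frac{m^2}{4-2\cos\theta_1-2\cos\theta_2}\Big)\frac{d\theta}{4\pi^2}\ge-Cm^2k .
\]
By \eqref{eq:bc1}, $F(b)\ge m^2(\frac12k^{4/3}-Ck-1)>m^2$, contrary to \eqref{eq:contra}. This proves \eqref{eq:Hstar}.

From now on $\nu=\nu_{H^*}$. Except in Step 4, $\nu^A$, $u_A$ and $p_A$ refer to $H=H^*$.

\subsubsection{STEP 2: the lifted interface has large holes}
We show that
\begin{equation}\label{eq:hole}
\nu(E_r)\ge c_\tau k^{-6}.
\end{equation}
Let $L=k^3r$. Call $A$ \emph{dense} if it meets $B_r(y)$ for every $y\in B_{2L}\cap\lfloor r\rfloor\Z^2$. There are at most $Ck^6$ such points $y$.

Let $A$ be dense and $w\in B_L$. Then $w$ is within distance $2r$ of $A$. We can also find $n=\lceil k\rceil$ points $z_i\in A$, within distance $Ckr$ of $w$ and at mutual distances at least $r$. By \eqref{eq:var}, the Gaussian variance of $X=\phi_w-\frac1n\sum_i\phi_{z_i}$ is at most
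\[
2g\log(kr)-(1-1/n)\,g\log r+C\le g\log r+C\log k .
\]
Its mean is at least $u_A(w)-a$, and $X\le\phi_w$. Put $u_1=h^*-c_*\tau k/2=c_*(\log r+\tau k/2)$. If $u_A(w)\ge u_1$, then \eqref{eq:BL} and \eqref{eq:wall} give
\[
p_A(w)\le r^{-2}e^{-2\tau k+C\log k},\qquad\text{hence}\qquad
-\Delta u_A(w)\le r^{-2}e^{-\tau k}.
\]

Run a simple random walk from $0$. Stop it when it enters $\{u_A<u_1\}$, which contains $A$, or when it leaves $B_L$, or at time $k^3r^2$. From any point of $B_L$ it hits $A$ within $r^2$ steps with probability at least $c/k$. So it is stopped by the time limit with probability at most $e^{-ck^2}$. By Doob's inequality, it is stopped by leaving $B_L$ with probability at most $Ck^{-3}$. Optional stopping and $u_A\le2k$ now give
\[
u_A(0)\le u_1+k^3e^{-\tau k}+Ck^{-2}\le u_1+1 .
\]
But $\nu(u_\cC(0))=h^*=u_1+c_*\tau k/2$. Using $u_\cC\le2k$ again, we see that $\cC$ fails to be dense with probability at least $c\tau$. A union bound and translation invariance give \eqref{eq:hole}.

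\subsubsection{STEP 3: creating an isolated contact}
We show that
\begin{equation}\label{eq:iso}
\nu(I_r)\ge e^{-2\ell-C\tau k}.
\end{equation}
Let $\mathcal A$ be the family of sets $A$ with $A\cap B_r=\emptyset$ and $u_A(0)\le h^*+\tau k$. By Jensen's inequality, the bounds of Lemma \ref{lem:tails} hold with $u_\cC(0)$ in place of $\phi_0$. Together with \eqref{eq:Hstar}, this gives $\nu(u_\cC(0)>h^*+\tau k)\le e^{-c\tau^2k}$. Hence $\nu(\cC\in\mathcal A)\ge k^{-7}$.

\smallskip\noindent\emph{The conditional mean.}
Fix $A\in\mathcal A$. By Lemma \ref{lem:cond}(iii), $u_A\ge h^*-2\tau k$ on $B_{r/2}$. Then \eqref{eq:BL} and \eqref{eq:wall} give $|\Delta u_A|\le e^{-3k/2}$ there. So on $B_{e^{k/2}}$ the function $u_A$ is within $o(1)$ of a harmonic function bounded by $2k$. The gradient estimate for harmonic functions gives $|u_A(w)-u_A(0)|\le1$ for $|w|\le e^{k/4}$. For $e^{k/4}<|w|\le r/2$ we have $u_A(w)-u_A(0)\ge-3\tau k$. Altogether,
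\begin{equation}\label{eq:meanreg}
u_A(w)-u_A(0)\ge-1-12\tau\log|w|,\qquad1\le|w|\le r/2 .
\end{equation}

\noindent\emph{The fluctuations.}
Let $\tilde\phi=\phi-u_A$, and let $M_j$ be the average of $\tilde\phi$ over $B_{2^j}$. For $2^{j-1}\le|w|<2^j$, both $\tilde\phi_w-M_j$ and $M_j-\tilde\phi_0$ have Gaussian variance at most $g\log|w|+C$. Since $c_*^2=4g$, \eqref{eq:BL} gives, for $K\ge1$,
\begin{gather*}
\nu^A\big(\tilde\phi_w-M_j\le-(c_*+\tau)\log|w|-K/3\big)\le C|w|^{-2-\tau}e^{-cK},\\
\nu^A\big(M_j-\tilde\phi_0\le-\tau\log2^{j-1}-K/3\big)\le Ce^{-c\tau^2j-c\tau K}.
\end{gather*}
We sum the first bound over $w$ and the second over $j$. Put $c_1=c_*+14\tau$. For a large constant $K=K_\tau$, the following event has $\nu^A$-probability at least $1/2$:
\begin{equation}\label{eq:reg}
\begin{gathered}
\phi_w\ge\phi_0-K-c_1\log|w|\quad\text{for }1\le|w|\le r/2,\\
\phi_w\le\phi_0+K\quad\text{for }w\sim0,\qquad|\phi_0-h^*|\le3\tau k .
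\end{gathered}
\end{equation}
By the pigeonhole principle there is an integer $n\in[h^*/2,h^*+3\tau k]$ such that
\[
V=\{\cC\in\mathcal A,\ \text{\eqref{eq:reg} holds},\ \phi_0-a\in(n,n+1]\}
\]
satisfies $\nu(V)\ge k^{-9}$.

\smallskip\noindent\emph{The shift.}
Define $s(0)=n$ and $s(w)=(n-K-c_1\log|w|)_+$ for $w\ne0$. Since $n/c_1\le\log(r/2)$, the function $s$ is supported in $B_{r/2}$. Since $\pi c_*^2=2$,
\[
\tfrac12\langle s,(m^2-\Delta)s\rangle\le\pi c_1n+C_\tau\le2\ell+C\tau k .
\]
On $V$, the configuration $\phi-s$ is still strictly above $a$ in $B_r$. Its heights at the neighbors of $0$ are at most $a+1+2K$. The ratio of the densities of $\nu$ at $\phi-s$ and at $\phi$ is
\[
\exp\Big(X-\tfrac12\langle s,(m^2-\Delta)s\rangle\Big),\qquad
X=\langle s,(m^2-\Delta)\phi-m^2H^*\rangle .
\]
For $A\in\mathcal A$, \eqref{eq:wall} gives $\nu^A(X)=\sum_ws(w)p_A(w)\ge0$. The Gaussian variance of $X$ is $\langle s,(m^2-\Delta)s\rangle\le Ck$. Thus $\nu(V\cap\{X\ge-\tau k\})\ge k^{-9}/2$, and the change of variables $\phi\mapsto\phi-s$ gives
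\[
\nu\big(\cC\cap B_r\subset\{0\},\ S_0\le C_\tau\big)\ge e^{-2\ell-C\tau k}.
\]
This event does not involve $\phi_0$. On it, the conditional probability that $0\in\cC$ is at least $c_\tau$. This proves \eqref{eq:iso}.

\subsubsection{STEP 4: isolated contacts are rarer under $\nu_0$}
In this step $H=0$. On $E_{r_1/4}$, Lemma \ref{lem:cond}(iii) gives $u_\cC(0)\ge h^*-3\tau k$. By \eqref{eq:contra}, this exceeds $h_0$ by at least $2\eta k$. So Lemma \ref{lem:tails} gives
\[
\nu_0(E_{r_1/4})\le e^{-\eta^2k}.
\]
Suppose that $x$ is the only contact in $B_{r_1}(x)$. Then $B_{r_1/4}(y)$ contains no contact whenever $r_1/4<|y-x|\le r_1/2$. A site $y$ arises in this way from at most one $x$. By translation invariance,
\[
\nu_0(I_{r_1})\le Cr_1^{-2}\nu_0(E_{r_1/4})\le Ce^{-2\ell+4\tau k-\eta^2k}.
\]
If $\tau/\eta^2$ is small enough, comparison with \eqref{eq:iso} yields
\begin{equation}\label{eq:compare}
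\nu_0(I_{r_1})\le\tfrac12\,\nu(I_r).
\end{equation}

\subsubsection{STEP 5: the effect of a second contact}
For $A\ni0$ let $\gamma[A]=\nu^A(\Gamma(S_0))$. This is a decreasing function of $A$. We prove a quantitative version of that fact: if $A'\subset A$, $A'\cap B_r=\{0\}$, and $A$ contains a site $z\in B_{r_1}\setminus\{0\}$, then
\begin{equation}\label{eq:influence}
\gamma[A']-\gamma[A]\ge e^{-C_\tau k^{3/4}}.
\end{equation}

For $t\in[0,1]$, let $u^t$ and $p^t$ be the functions $u_{A'}$ and $p_{A'}$ in the external field $J=-t\delta_z$. By monotonicity, $\nu^A$ is dominated by the measure $\nu^{A'}$ in the field $-\delta_z$. Since $\Gamma'\ge c$ on $[0,\infty)$, for any neighbor $e$ of $0$
\begin{equation}\label{eq:int}
\gamma[A']-\gamma[A]\ge c\big(u^0(e)-u^1(e)\big)=c\int_0^1\big(-\partial_tu^t(e)\big)\,dt .
\end{equation}
Fix $t$ and let $D=B_r\setminus\{0\}$. In Appendix A.2 we show that $-\partial_tu^t\ge v$ on $D$, where
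\begin{equation}\label{eq:resp}
(-\Delta+\kappa)v=\delta_z\ \text{ in }D,\qquad v=0\ \text{ outside }D,
\end{equation}
for a potential $\kappa$ which satisfies
\begin{equation}\label{eq:kappa}
0\le\kappa\le C,\qquad\kappa\le C\big(\sqrt k\,p^t+m^2\big).
\end{equation}

We first bound the total force of the wall near the origin. Let $\psi(w)$ be the probability that the simple random walk from $w$ visits $B_{4r_1}$ before leaving $B_r$. The function $-\Delta\psi$ is nonpositive outside $B_{4r_1}$. Its total mass on $B_{4r_1}$, where it is nonnegative, is at most $C/\log(r/4r_1)$. Since $0\le u^t\le2k$,
\[
\langle\psi,-\Delta u^t\rangle=\langle u^t,-\Delta\psi\rangle\le C/\tau .
\]
On $D$, \eqref{eq:wall} gives $-\Delta u^t\ge p^t-2km^2-\delta_z$. At the origin, Lemma \ref{lem:cond}(ii) gives $-\Delta u^t(0)\ge-C$. As $km^2r^2\to0$, it follows that
\begin{equation}\label{eq:total}
\sum_{w\in B_{4r_1}\setminus\{0\}}p^t(w)\le C_\tau,\qquad
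\sum_{w\in B_{4r_1}\setminus\{0\}}\kappa(w)\le C_\tau\sqrt k .
\end{equation}

We now use a logarithmic energy estimate, as in Moser's proof of the Harnack inequality \cite{Mos}. Choose $\chi$ with values in $[0,1]$, equal to $1$ on $B_{2r_1}\setminus\{0\}$ and to $0$ at the origin and outside $B_{4r_1}$, with $\sum_{\{x,y\}}(\chi_x-\chi_y)^2\le C$. The function $v$ is positive on $D$. For an edge $\{x,y\}$ of $D$,
\[
(v_x-v_y)\Big(\frac{\chi_x^2}{v_x}-\frac{\chi_y^2}{v_y}\Big)
=(\chi_x-\chi_y)^2-\Big(\chi_x\sqrt{\frac{v_y}{v_x}}-\chi_y\sqrt{\frac{v_x}{v_y}}\Big)^2 .
\]
When $\chi_x=\chi_y=1$, the last square is at least $(\log v_x-\log v_y)^2$. Multiply \eqref{eq:resp} by $\chi^2/v$ and sum by parts. The four edges at the origin contribute at most $4$. By \eqref{eq:total},
\[
\sum_{\{x,y\}\subset B_{2r_1}\setminus\{0\}}(\log v_x-\log v_y)^2\le C+\sum_w\kappa(w)\chi_w^2\le C_\tau\sqrt k .
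\]
The effective resistance between $e$ and $z$ in $B_{2r_1}\setminus\{0\}$ is at most $Ck$. Hence
\[
|\log v(e)-\log v(z)|\le C_\tau k^{3/4}.
\]
Finally $v(z)\ge1/(4+\kappa(z))\ge c$. With \eqref{eq:int}, this proves \eqref{eq:influence}.

\subsubsection{STEP 6: conclusion}
By monotonicity we can couple a contact set $\cC'$ sampled from $\nu(\,\cdot\mid0\in\cC)$ with a contact set $\cC''$ sampled from $\nu_0(\,\cdot\mid0\in\cC)$, so that $\cC'\subset\cC''$. Let $\mathbf P$ be the coupling. We have $\gamma_{H^*}=\mathbf P(\gamma[\cC'])$. Since lowering $H$ lowers each conditional measure, we also have $\gamma_0\le\mathbf P(\gamma[\cC''])$. By \eqref{eq:influence},
\begin{align*}
\gamma_{H^*}-\gamma_0
&\ge e^{-C_\tau k^{3/4}}\,\mathbf P\big(\cC'\cap B_r=\{0\},\ \cC''\cap B_{r_1}\ne\{0\}\big)\\
&\ge e^{-C_\tau k^{3/4}}\Big(\frac{\nu(I_r)}{\rho_{H^*}}-\frac{\nu_0(I_{r_1})}{\rho_0}\Big).
\end{align*}
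Multiply by $\rho_{H^*}$, and use $\rho_{H^*}\le\rho_0$, \eqref{eq:compare} and \eqref{eq:iso}. This gives
\[
\rho_{H^*}(\gamma_{H^*}-\gamma_0)\ge e^{-2\ell-C\tau k}=m^2e^{(2\eta-C\tau)k}.
\]
On the other hand, \eqref{eq:balance} and \eqref{eq:Hstar} give
\[
\rho_{H^*}(\gamma_{H^*}-\gamma_0)=m^2(H^*-h^*)+\frac{\rho_{H^*}}{\rho_0}\,m^2h_0\le2m^2k .
\]
Here $C$ does not depend on $\tau$. If $\tau<\eta/C$, the two bounds are incompatible for small $m$. So \eqref{eq:contra} is impossible, and the proposition follows by taking $4\eta\le\eps$. \qed

\subsection{Proof of Theorem \ref{theo}}
By Proposition \ref{pro:bc} we may take $I=[b_c,b_c+1]$. Fix $\eps\in(0,1/10)$. If $m$ is small and $F(b)\le m^2$, then Proposition \ref{pro:height} and the second bound of Lemma \ref{lem:tails} give, for large $N$,
\[
\rho_0=\nu_0(\phi_0\le a)\le e^{-(h_0-a)^2/2G}\le m^{2-5\eps}.
\]
Let $b>b_c$ be close to $b_c$, and choose $m^2=2F(b)$. This $m$ is small, because $F$ is continuous and $F(b_c)=0$. Apply \eqref{eq:bc2} with $b_1=b$ and let $b_2\downarrow b$. We obtain
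\[
F'(b)\le\big(2F(b)\big)^{1-5\eps/2}.
\]
By convexity, $F'(b)\ge F(b)/(b-b_c)\ge F(b)$. This proves \eqref{eq:main}.

The same two inequalities show that $F(b_c+\delta)^{5\eps/2}\le2\delta$ for small $\delta$. Since $\eps$ is arbitrary, $F$ vanishes faster than any power of $\delta$. By \eqref{eq:main}, so does $F'$. \qed

\subsection{Proof of Corollary \ref{cor}}
Fix a small $\eps>0$, and let $F=F(b_c+\delta)$ and $R=F^{-1/2+\eps}$. By convexity and Theorem \ref{theo}, for small $\delta$
\[
\limsup_NN^{-2}P_{N,b_c+\delta}\big(|\cC\cap\Lambda_N|\big)\le F^{1-\eps}.
\]
So, as $N\to\infty$, the expected fraction of sites within distance $R$ of a contact or of the boundary is at most $CR^2F^{1-\eps}=CF^\eps$. At every other site, monotonicity and \eqref{eq:BDG} show that the mean height given $\cC$ is at least $(c_*-\eps)\log R$. Since $c_*/2=1/\sqrt{2\pi}$, the first claim follows. The second is then a consequence of Theorem \ref{theo}. \qed

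\appendix
\section{}

\subsection{Boundary conditions}
We prove \eqref{eq:bc1} and \eqref{eq:bc2}. In this subsection, constants may depend on $m$, $H$ and $b$. Let $Z_N^m(b,H)$ be the partition function $Z_N(b)$ with the extra weight $\exp(-\frac{m^2}2\sum_{x\in\Lambda_N}(\phi_x-H)^2)$. We claim that
\begin{equation}\label{eq:torusbox}
\log Z_N^\T(b,H)=\log Z_N^m(b,H)+O(N).
\end{equation}

Write $\T=\Lambda_N\cup\partial$, where $\partial$ is the union of two lines. Setting $\phi=0$ on $\partial$ turns the torus into the box. The only terms of $\cE$ that couple $\partial$ to $\Lambda_N$ are $-\phi_x\phi_y\le0$, for $x\in\partial$ and $y\in\Lambda_N$ with $x\sim y$. Restricting the heights on $\partial$ to $[0,1]$ therefore gives $Z_N^\T\ge e^{-CN}Z_N^m$.

Conversely, $\nu_H(\phi_x^2)\le C$ by \eqref{eq:BL} and Lemma \ref{lem:cond}(i). So with $\nu_H$-probability at least $1/2$, the sum of $\phi_x^2$ over $\partial$ and its neighbors is at most $CN$. On this event, setting $\phi=0$ on $\partial$ changes the total energy by at most $CN$. The admissible values on $\partial$ have $\pi_b^{\otimes\partial}$-measure at most $e^{CN}$. Hence $Z_N^\T\le e^{CN}Z_N^m$, which proves \eqref{eq:torusbox}.

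Since $Z_N^m(b,H)\le Z_N(b)$, we get \eqref{eq:bc1}. When $H=0$, the mass term is a decreasing weight on $[0,\infty)$, so it increases the expected number of contacts. Integrating in $b$, and then using \eqref{eq:torusbox} and the convexity of $\log Z_N^\T$ in $b$,
\[
\log\frac{Z_N(b_2)}{Z_N(b_1)}\le\log\frac{Z^m_N(b_2,0)}{Z^m_N(b_1,0)}
\le N^2(b_2-b_1)\,\rho_0\big|_{b=b_2}+O(N).
\]
This gives \eqref{eq:bc2}. \qed

\subsection{A lower bound on the response}
We prove \eqref{eq:resp} and \eqref{eq:kappa}. The argument is a heat-bath version of the Helffer--Sj\"ostrand random walk representation (see \cite{DGI}), combined with Jensen's inequality. The heat-bath form allows for the hard wall. We work under $\nu^{A'}$ in the field $J=-t\delta_z$.

\smallskip\noindent\emph{One update.}
Let $\bar\Phi$ be the standard Gaussian tail function, and let $\omega=-\bar\Phi'/\bar\Phi$ be its hazard rate. For $w\in D$ put $\alpha=\sqrt\lambda\,(a-S_w/\lambda)$, so that $\alpha\le C$. We resample $\phi_w$ from its conditional law by setting
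\[
\phi_w=S_w/\lambda+Y/\sqrt\lambda,\qquad\bar\Phi(Y)=U\,\bar\Phi(\alpha),
\]
with $U$ uniform on $(0,1)$. The conditional density of $\phi_w$ at $a$ is $\sqrt\lambda\,\omega(\alpha)$. Differentiating,
\[
\frac{\partial\phi_w}{\partial S_w}=\frac\theta\lambda,\qquad
\theta=1-\frac{\omega(\alpha)}{\omega(Y)}\in(0,1).
\]
We claim that, with the expectation taken over $U$,
\begin{equation}\label{eq:theta}
E(-\log\theta)\le C(1+|\alpha|)\,\omega(\alpha).
\end{equation}
Let $d=1/(1+|\alpha|)$. On $[\alpha,\alpha+d]$ we have $(\log\omega)'(y)=\omega(y)-y\ge c/d$, and $\omega$ is increasing on $\R$. Hence $\theta\ge c\min((Y-\alpha)/d,1)$. The density of $Y$ on $[\alpha,\alpha+d]$ is at most $C\omega(\alpha)$, so this interval contributes at most $C\omega(\alpha)$. Elsewhere $-\log\theta\le C(1-\theta)$, and
\[
E(1-\theta)=\omega(\alpha)\int_\alpha^\infty\frac{\bar\Phi(y)}{\bar\Phi(\alpha)}\,dy\le C(1+|\alpha|)\,\omega(\alpha).
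\]
This proves \eqref{eq:theta}.

Let $\kappa_0(w)$ be the mean of $-\log\theta$ when the configuration is in equilibrium. The right side of \eqref{eq:theta} is bounded, and it is at most $m^2$ when $|\alpha|\ge3\sqrt k$. Therefore
\[
\kappa_0\le C,\qquad\kappa_0\le C\sqrt k\,p^t+m^2 .
\]
So $\kappa:=\lambda e^{\kappa_0}-4$ satisfies \eqref{eq:kappa}.

\smallskip\noindent\emph{Many updates.}
Start from an equilibrium configuration, and sweep $n$ times through $D$ in a fixed order, using independent uniform variables. For a fixed initial configuration and fixed uniform variables, the final height $\phi^{(n)}_w$ is a smooth increasing function of $J_z$. The equilibrium measure also increases with $J_z$. A monotone coupling and Fatou's lemma thus give
\[
-\partial_tu^t(w)\ge E\big(\partial\phi^{(n)}_w/\partial J_z\big).
\]
By the chain rule, the derivative on the right is a sum of positive terms. There is one term for each nearest-neighbor path from $w$ to $z$ in $D$ with fewer than $n$ steps. It is the product of the factors $\theta/\lambda$ at the updates met when the path is followed backwards in time. Every update is applied to an equilibrium configuration. By Jensen's inequality, the mean of this product is at least the product of $e^{-\kappa_0(x)}/\lambda=1/(4+\kappa(x))$ over the successive vertices $x$ of the path. As $n\to\infty$, the sum over paths converges to the solution $v(w)$ of \eqref{eq:resp}. Hence $-\partial_tu^t\ge v$. \qed

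\end{document}
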